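\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{subsection}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\Wt}{\widetilde{W}}
\newcommand{\afr}{\mathfrak{a}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\set}[2]{\{\,#1\ ;\ #2\,\}}
\newcommand{\Ltop}{\Lambda^{\mathrm{top}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Fl}{Fl}
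\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{The generic $F$-zips of Newton strata}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\scshape Abstract.\ }
By a theorem of Oort, the $a$-number is at most one at the generic points of the Newton strata of the Siegel moduli space. For every unramified reductive group and every minuscule cocharacter we determine the generic Bruhat stratum and the generic Ekedahl--Oort stratum of each irreducible component of each Newton stratum. The Bruhat stratum is read off from a tensor product of two crystals for the dual group. We also obtain a finite formula for the dimension of every intersection of a Newton stratum with an Ekedahl--Oort stratum. As an application we compute the dimensions of all $a$-number strata in the supersingular locus of a unitary Shimura variety of arbitrary signature at an inert prime.

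\section*{Introduction}

\subsection*{Background}

The reduction of a Shimura variety at a good prime is stratified in three ways. The Newton strata record the isogeny class of the $p$-divisible group. The Ekedahl--Oort strata, or \emph{zip strata}, record its $F$-zip with additional structure \cite{PWZ}. The coarser \emph{Bruhat strata}, introduced by Wedhorn \cite{Wed}, only remember how the Hodge filtration and the conjugate filtration lie with respect to each other. They generalize the strata of constant $a$-number.

A first question about the relation between these stratifications is which $F$-zip occurs at a generic point of a Newton stratum. For principally polarized abelian varieties Oort showed that its $a$-number is at most $1$ (\cite{Oo}, building on \cite{dJO}). This is a key step in his determination of the dimensions and closure relations of the Newton strata. For general groups the components of one Newton stratum fall into many classes. Their number is a weight multiplicity for the dual group, as conjectured by Chen and Zhu and proved in \cite{XZ}, \cite{HV}, \cite{ZZ}, \cite{Nie}. The generic $F$-zip depends on the class.

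It is known for Hilbert--Blumenthal varieties (see \cite{TX}) and when the Newton strata are unions of zip strata, as for $\GU(1,n-1)$ (\cite{VW}, \cite{GHN}). The results on Coxeter elements in \cite{MV} and \cite{HNY} give it for certain components in general. Here we determine it for all components.

\subsection*{Newton strata, zip strata and Bruhat strata}

Let $G$ be an unramified reductive group over a local field, with Weyl group $W$ and Frobenius $\sigma$, and let $\mu$ be a dominant minuscule cocharacter. Fix $b$ such that the affine Deligne--Lusztig variety $X_\mu(b)$ is non-empty. Let $\nu$ be its dominant Newton point and $J_b$ its $\sigma$-centralizer. The remaining notation is explained in Section~\ref{Notation}.

For a $\sigma$-orbit $O$ of simple roots let $\omega_O$ be the sum of the corresponding fundamental weights, and put $c_O(\lambda) := \pair{\omega_O}{\nu-\lambda}$ for a cocharacter $\lambda$. Let $\Delta_b$ be the union of the orbits $O$ with $c_O(\mu)\notin\ZZ$, and let $W_b\subseteq W$ be the parabolic subgroup of type $\Delta_b$. Define
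\begin{align*}
\Lambda(b) &:= \set{\lambda\in W\mu}{c_O(\lambda)>0 \text{ for } O\subseteq\Delta_b,\ c_O(\lambda)=0 \text{ otherwise}},\\
\Ltop(b) &:= \set{\lambda\in W\mu}{0\le c_O(\lambda)<1 \text{ for all } O}\subseteq\Lambda(b).
\end{align*}
For $\lambda\in\Lambda(b)$ there is a unique $w_\lambda\in W_b$ such that the linear equation
\[
w_\lambda\sigma(v) = v+\lambda-\nu
\]
has a real solution $v$ that is dominant for $\Delta_b$ (Proposition~\ref{FixedPoint}). We set $x_\lambda := \eps^\lambda w_\lambda$, an element of the extended affine Weyl group. If $\Delta_b$ is empty, then $x_\lambda$ is the translation $\eps^\lambda$.

Zip strata are indexed by the elements $y\in W\eps^\mu W$ that are minimal in $Wy$. Write an arbitrary $x\in W\eps^\mu W$ as $uy$ with $u\in W$ and $y$ minimal, replace it by the Demazure product $y*\sigma(u)$, and repeat. The factor $y$ eventually becomes constant, and we call its final value $\gamma(x)$. Bruhat strata correspond to the irreducible summands of the representation $V_\mu\otimes V_{\sigma\mu}$ of the dual group, that is, to the connected components of its crystal $W\mu\times W\sigma\mu$ (Lemma~\ref{BruhatTensor}).

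\begin{introtheorem}\label{ThmGeneric}
There is a bijection between $\Ltop(b)$ and the set of $J_b$-orbits of irreducible components of $X_\mu(b)$ with the following property. On every component in the orbit attached to $\lambda$,
\begin{enumerate}
\item[\textup{(1)}] the generic zip stratum is the one indexed by $\gamma(x_\lambda)$;
\item[\textup{(2)}] the generic Bruhat stratum is the connected component of the crystal that contains $(w_\lambda^{-1}\lambda,\,\sigma\lambda)$.
\end{enumerate}
\end{introtheorem}

The proof also gives the non-generic intersections. Let $Z$ be a locally closed union of zip strata, for instance one zip stratum or one Bruhat stratum, and let $X_\mu(b)_Z$ be the corresponding part of $X_\mu(b)$. Let $c(x,Z)$ be the codimension of $Z\cap IxI$ in the Iwahori double coset $IxI$, with $c(x,Z)=\infty$ if the intersection is empty. This number does not involve $b$, and it is computed by a recursion in the finite set $W\eps^\mu W$ (Remark~\ref{Recursion}). We put $\dim\emptyset=-\infty$.

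\begin{introtheorem}\label{ThmDim}
One has
\[
\dim X_\mu(b)_Z = \pair{\rho}{\mu-\nu} - \min_{\lambda\in\Lambda(b)}\Bigl(\tfrac12\ell(w_\lambda)+c(x_\lambda,Z)\Bigr).
\]
In particular, $Z$ meets the Newton stratum of $b$ if and only if it meets $Ix_\lambda I$ for some $\lambda\in\Lambda(b)$.
\end{introtheorem}

The first section computes the generic zip stratum and the generic Bruhat stratum of an Iwahori double coset. The second constructs the elements $x_\lambda$. In the third we cut $X_\mu(b)$ into pieces and prove the theorems.

The pieces themselves are not new. They combine the semi-modules of \cite{dJO} with the reduction to a Levi subgroup of \cite{GHKR1}, as in \cite{XZ}, \cite{HV}, \cite{Nie}. Lang's theorem is used as in the superset method of \cite{GHKR2}, which gives an algorithm for dimensions at Iwahori level; see also \cite{Zie} for a non-emptiness criterion for $p$-divisible groups. What we add is that each piece is stratified exactly like one explicit double coset $Ix_\lambda I$, together with the computation of the generic strata. We quote the equidimensionality of $X_\mu(b)$ and the number of $J_b$-orbits of its components. Cocharacters that are not minuscule and levels that are not hyperspecial are not treated.

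\subsection*{Applications}

Both theorems carry over to Shimura varieties of Hodge type (Corollary~\ref{Shimura}). In the fourth section we make them explicit for the supersingular locus $S^{\rm ss}$ of the Shimura variety of $\GU(r,s)$ at an odd inert prime of hyperspecial level, where $1\le r\le s$ and $n=r+s$. The $a$-number takes the values $n-2k$ with $0\le k\le r$. Call a word with $r$ ones and $s$ zeros \emph{symmetric} if it has the form $\mathsf{a}\,\mathsf{m}\,\bar{\mathsf{a}}$, where $\bar{\mathsf{a}}$ is the reverse of $\mathsf{a}$ and $\mathsf{m}$ is empty, $0$, $1$ or $10$. Its \emph{height} is the maximal excess of ones over zeros in an initial segment, the empty segment included.

\begin{introtheorem}\label{ThmUnitary}
\begin{enumerate}
\item[\textup{(1)}] For the basic class $b$, the $J_b$-orbits of components of $X_\mu(b)$ correspond to the symmetric words. The generic $a$-number for a word of height $h$ is $s-r+2h$.
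\item[\textup{(2)}] The locus in $S^{\rm ss}$ where $a=n-2k$ is empty if $k=r=s$. Otherwise its dimension is
\[
\begin{cases}
k\,(s+\lfloor r/2\rfloor-k), &\text{if } 0\le k\le r/2;\\
\lfloor rs/2\rfloor=\dim S^{\rm ss}, &\text{if } r/2\le k\le r.
\end{cases}
\]
\end{enumerate}
\end{introtheorem}

Thus no uniform bound like Oort's holds. For $r=s=2m$ there are $\binom{2m}{m}$ orbits. Only $2^m$ of them have the smallest possible generic $a$-number $2$, and each of the values $2,4,\dots,2m$ is generic on some component. Part (2) is the unitary counterpart of Harashita's theorem for the Siegel case \cite{Har}. For recent work on the zip strata that meet the supersingular locus, in the Siegel case and partially in the unitary case, see \cite{Mul} and \cite{ABFGGN}.

\section{Zip strata and Bruhat strata in Iwahori double cosets}

\subsection{General notation}\label{Notation}

Let $F$ be a non-archimedean local field with uniformizer $\eps$. Let $L$ be the completion of its maximal unramified extension, $\Ocal$ its ring of integers, $\Bbbk$ its residue field and $\sigma$ its Frobenius. If $F$ has characteristic zero, varieties over $\Bbbk$ are understood to be perfect. We identify varieties with their sets of $\Bbbk$-points.

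Let $G$ be a connected reductive group over the ring of integers of $F$, with a maximal torus and a Borel subgroup $T\subseteq B$. The half sum of the positive roots is $\rho$. Fundamental weights are taken to be rational characters that vanish on the center. Put $V:=X_*(T)\otimes\RR$, and fix a scalar product on $V$ that is invariant under $W$ and $\sigma$. The average of the $\sigma$-orbit of $v\in V$ is denoted by $v^\diamond$.

Let $K:=G(\Ocal)$. Let $K_1$ be the kernel of $K\to G(\Bbbk)$, and let $I$ be the inverse image of $B(\Bbbk)$. We write $\eps^\lambda:=\lambda(\eps)$. The extended affine Weyl group $\Wt=X_*(T)\rtimes W$ carries the length function, the Bruhat order and the Demazure product $*$ defined by $I$. Thus $I(x*x')I$ is dense in $IxIx'I$. A dot denotes a representative in the normalizer of $T$.

To $v\in V$ we attach the parahoric subgroup generated by $T(\Ocal)$ and the root subgroups $U_\alpha(\eps^n\Ocal)$ with $n+\pair{\alpha}{v}\ge0$. With this convention $\eps^\lambda w$ acts on $V$ by $v\mapsto wv-\lambda$.

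Fix a dominant minuscule cocharacter $\mu$. Then $\Fl_\mu:=K\eps^\mu K/K$ is a flag variety of $G_\Bbbk$ on which $K_1$ acts trivially. Its $B$-orbits are the cells $C_\lambda:=I\eps^\lambda K/K$ for $\lambda\in W\mu$, and
\begin{equation}\label{CellDim}
\dim C_\lambda=\#\set{\alpha>0}{\pair{\alpha}{\lambda}=1}=\pair{\rho}{\mu+\lambda}.
\end{equation}
The same applies to $\sigma\mu$ and to $-\mu$. In particular $\dim C_{-\lambda}=\pair{\rho}{\mu-\lambda}$.

For $b\in G(L)$ put
\[
X_\mu(b):=\set{gK\in G(L)/K}{g^{-1}b\sigma(g)\in K\eps^\mu K}.
\]
The group $J_b:=\set{g\in G(L)}{g^{-1}b\sigma(g)=b}$ acts on it.

\subsection{Zip strata}

For $y\in W\eps^\mu W$ minimal in $Wy$, let $Z_y$ be the set of $K$-$\sigma$-conjugates of elements of $K_1\dot yK_1$. The $Z_y$ form a partition of $K\eps^\mu K$ into finitely many locally closed subsets, and $IyI\subseteq Z_y$ (\cite{Vi}, Theorem~1.1; \cite{HR}, Theorem~6.1). These are the zip strata. Here all topological notions refer to the variety $K_1\backslash K\eps^\mu K/K_1$.

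From now on $Z$ denotes a locally closed union of zip strata, and $X_\mu(b)_Z$ is the set of $gK$ with $g^{-1}b\sigma(g)\in Z$. For $x\in W\eps^\mu W$ the set
\[
B_Z(x):=\set{\beta\in B(\Bbbk)}{\beta\dot x\in Z}
\]
is well defined because $K_1Z=Z$. For $i,i'\in I$ the element $i\dot x\sigma(i')$ is $K$-$\sigma$-conjugate to $i'i\dot x$. The orbit map $B\times B\to K_1\backslash IxI/K_1$ and the multiplication $B\times B\to B$ are open surjections with equidimensional fibers. Hence
\begin{equation}\label{CodimB}
c(x,Z)=\operatorname{codim}(B_Z(x),B).
\end{equation}
Exactly one zip stratum meets $IxI$ in a dense subset. We call it the generic zip stratum of $IxI$.

\begin{proposition}\label{Rotation}
Let $x\in W\eps^\mu W$. Put $x_0:=x$. Write $x_n=u_ny_n$ with $u_n\in W$ and $y_n$ minimal in $Wy_n$, and put $x_{n+1}:=y_n*\sigma(u_n)$. Then $y_n$ has a constant value $\gamma(x)$ for large $n$, and $Z_{\gamma(x)}$ is the generic zip stratum of $IxI$.
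\end{proposition}

\begin{proof}
As $Iu_nI\subseteq K$, the irreducible sets $Ix_nI=Iu_nI\cdot Iy_nI$ and $Iy_nI\cdot I\sigma(u_n)I$ have the same $K$-$\sigma$-conjugates. So they have the same generic zip stratum, and it is also that of $Ix_{n+1}I$.

We have $\ell(x_{n+1})\le\ell(x_n)$ and $y_n\le x_{n+1}$. Passing to minimal coset representatives preserves the Bruhat order, so $y_n\le y_{n+1}$. Hence there is $n_0$ such that $y:=y_n$ and $\ell(u_n)$ are constant for $n\ge n_0$. For such $n$ we have $y\sigma(u_n)=u_{n+1}y$, and lengths add on both sides.

Let $\sigma(u_n)=s_1\cdots s_m$ be a reduced word. We show by induction on $i$ that $s_i':=ys_iy^{-1}$ is a simple reflection of $W$. The element $ys_1\cdots s_i=s_1'\cdots s_{i-1}'ys_i$ has length $\ell(y)+i$. Thus $y<ys_i\le y\sigma(u_n)$, and the minimal element of $Wys_i$ is $y$. As $\ell(ys_i)=\ell(y)+1$, the claim follows.

Therefore $s\mapsto y\sigma(s)y^{-1}$ permutes the union $J$ of the supports of the $u_n$ for $n\ge n_0$. Let $L_J$ be the standard Levi subgroup of $G_\Ocal$ of type $J$. Then $g\mapsto\dot y\sigma(g)\dot y^{-1}$ preserves $L_J(\Ocal)$ and induces a Frobenius endomorphism of $L_J(\Bbbk)$. Let $U$ be the pro-unipotent radical of the parahoric subgroup $IW_JI$. We have $Iu_nyI\subseteq UL_J(\Ocal)\dot y\sigma(U)$. By Lang's theorem every element of this set is $L_J(\Ocal)$-$\sigma$-conjugate to an element of $U\dot y\sigma(U)\subseteq IyI$. Hence $Ix_nI\subseteq Z_y$ for $n\ge n_0$.
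\end{proof}

\begin{remark}\label{Recursion}
This procedure is a variant of B\'edard's algorithm \cite{Bed} and of He's partial conjugation \cite{He}. The latter computes all the numbers $c(x,Z)$. Let $s\in W$ be a simple reflection with $sx<x$. Moving the factor $IsI$ to the right gives
\[
c(x,Z)=\begin{cases}
c(sx\sigma(s),Z), &\text{if }\ell(sx\sigma(s))=\ell(x);\\
\min\{c(sx,Z),\,1+c(sx\sigma(s),Z)\}, &\text{otherwise}.
\end{cases}
\]
By \cite{He}, Section~3, such steps lead to elements of the kind met at the end of the proof above. Their double cosets lie in a single zip stratum. We will not need this recursion.
\end{remark}

\subsection{Bruhat strata and tensor products}

An element $g\in K\eps^\mu K$ defines the pair of flags
\[
(g^{-1}K,\ \sigma(g)K)\in\Fl_{-\mu}\times\Fl_{\sigma\mu}.
\]
These are the Frobenius twists of the Hodge flag and of the conjugate flag. The $G(\Bbbk)$-orbit of the pair depends only on the zip stratum of $g$. The loci where this orbit is constant are the Bruhat strata of \cite{Wed}.

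For a simple root $\alpha$ define a partial map on $W\mu\times W\sigma\mu$ by
\[
e_\alpha(\lambda_1,\lambda_2):=\begin{cases}
(s_\alpha\lambda_1,\lambda_2), &\text{if }\pair{\alpha}{\lambda_1}=-1\text{ and }\pair{\alpha}{\lambda_2}\ge0;\\
(\lambda_1,s_\alpha\lambda_2), &\text{if }\pair{\alpha}{\lambda_1}\le0\text{ and }\pair{\alpha}{\lambda_2}=-1.
\end{cases}
\]
These are the raising operators of the crystal of $V_\mu\otimes V_{\sigma\mu}$, realized by concatenations of two straight paths \cite{Lit}. No $e_\alpha$ is defined on $(\lambda_1,\lambda_2)$ if and only if $\lambda_1=\mu$ and $\mu+\lambda_2$ is dominant. Each connected component contains exactly one such pair, and $\mu+\lambda_2$ is its highest weight.

\begin{lemma}\label{BruhatTensor}
The Bruhat strata are the sets $\set{g\in K\eps^\mu K}{g\sigma(g)\in K\eps^\eta K}$, where $\eta$ runs through the highest weights of the connected components of $W\mu\times W\sigma\mu$.
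\end{lemma}

\begin{proof}
Sending $(\lambda_1,\lambda_2)$ to $(\eps^{-\lambda_1}K,\eps^{\lambda_2}K)$ identifies the $W$-orbits on $W\mu\times W\sigma\mu$ with the $G(\Bbbk)$-orbits on $\Fl_{-\mu}\times\Fl_{\sigma\mu}$. If the pair of flags of $g$ lies in the orbit of $(\lambda_1,\lambda_2)$, then $g\sigma(g)\in K\eps^{\lambda_1+\lambda_2}K$. Each $W$-orbit contains a unique pair $(\mu,\lambda_2)$ such that $\lambda_2$ is dominant for the stabilizer of $\mu$. As $\lambda_2$ is minuscule, this condition says that $\mu+\lambda_2$ is dominant.
\end{proof}

The next result is a geometric form of the minuscule case of the path model for Kostant--Kumar modules (compare \cite{KRV}).

\begin{proposition}\label{GenericBruhat}
Let $x=\eps^\lambda w$ with $\lambda\in W\mu$ and $w\in W$. The generic Bruhat stratum of $IxI$ is the connected component containing $(w^{-1}\lambda,\sigma\lambda)$.
\end{proposition}

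\begin{proof}
The pair of flags of $\beta\dot x$ is $(\eps^{-w^{-1}\lambda}K,\sigma(\beta)\eps^{\sigma\lambda}K)$. Let $\eta(\lambda_1,\lambda_2)$ be the generic relative position on $C_{-\lambda_1}\times C_{\lambda_2}$. By $B$-invariance it may be computed with either flag fixed. It suffices to show that it is the connected component of $(\lambda_1,\lambda_2)$.

If $\pair{\alpha}{\lambda_2}\ge0$, the closure of $C_{\lambda_2}$ is stable under the minimal parabolic subgroup of $\alpha$. Applying $\dot s_\alpha$ shows $\eta(\lambda_1,\lambda_2)=\eta(s_\alpha\lambda_1,\lambda_2)$. In the same way $\eta(\lambda_1,\lambda_2)=\eta(\lambda_1,s_\alpha\lambda_2)$ if $\pair{\alpha}{\lambda_1}\le0$. So $\eta$ is invariant under all $e_\alpha$, and we may assume that $\lambda_1=\mu$ and that $\mu+\lambda_2$ is dominant. Then $C_{-\mu}$ is a point, and $C_{-\mu}\times C_{\lambda_2}$ lies in the orbit of $(\eps^{-\mu}K,\eps^{\lambda_2}K)$.
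\end{proof}

\section{The elements attached to a Newton point}

\subsection{Reduction to a superbasic element}\label{Superbasic}

Fix $b$ with $X_\mu(b)\ne\emptyset$, and let $\nu$ be its dominant Newton point. We recall the standard reduction to a superbasic element (\cite{CKV}, Section~3.1; \cite{HV}, Section~5).

There are a $\sigma$-stable standard parabolic subgroup $P=MN$ and an element $\tau$ of length zero in $\Wt_M=X_*(T)\rtimes W_M$ with the following properties. The element $\dot\tau$ is $\sigma$-conjugate to $b$, it is superbasic in $M$, and its Newton point in $M$ is $\nu$. In particular $\nu$ is central in $M$. Every simple factor of $M^{\rm ad}$ is an unramified Weil restriction of some $\PGL_h$, and the Kottwitz invariant of $\tau$ in this factor is a generator $m$ of $\ZZ/h$. Thus $\tau\sigma$ permutes the nodes of the affine Dynkin diagram of the factor transitively. We assume from now on that $b=\dot\tau$.

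Write $V=V_M\oplus V^M$, where $V_M$ is spanned by the coroots of $M$ and $V^M$ is annihilated by the roots of $M$. An \emph{$M$-alcove} is a connected component of the complement of the affine root hyperplanes of $M$ in $V$. Let $\kappa_M\colon\Wt_M\to\pi_1(M)_\sigma$ be the Kottwitz map.

\begin{lemma}\label{LeviType}
The set of simple roots of $M$ is $\Delta_b$. For $\lambda\in W\mu$ one has $\kappa_M(\eps^\lambda)=\kappa_M(\tau)$ if and only if $\nu-\lambda^\diamond\in V_M$.
\end{lemma}

\begin{proof}
Let $\tau\in\eps^{\lambda_0}W_M$. Then $\nu-\lambda_0^\diamond\in V_M$. As $X_\mu(b)\ne\emptyset$, the images of $\mu$ and $\lambda_0$ in $\pi_1(G)_\sigma$ agree. Hence $c_O(\mu)\equiv c_O(\lambda_0)$ modulo $\ZZ$. If $O$ does not belong to $M$, then $c_O(\lambda_0)=0$. If $O$ is the $i$-th orbit in a factor as above, then $c_O(\lambda_0)\equiv im/h$, which is not an integer.

The kernel of $\pi_1(M)_\sigma\to\pi_1(G)_\sigma$ is freely generated by the $\sigma$-orbits of simple coroots outside $M$. It contains the class of $\lambda-\lambda_0$. So this class vanishes if and only if it vanishes rationally, which gives the second assertion.
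\end{proof}

Since $\nu-\mu^\diamond$ lies in the span of the coroots, we see that $\Lambda(b)$ consists of those $\lambda\in W\mu$ for which $\nu-\lambda^\diamond$ is a non-negative linear combination of the simple coroots of $M$. All coefficients are then positive, because the $c_O(\lambda)$ for $O\subseteq\Delta_b$ are not integers.

\subsection{A fixed point problem}

\begin{proposition}\label{FixedPoint}
Let $\lambda\in\Lambda(b)$.
\begin{enumerate}
\item[\textup{(1)}] There is a unique $w=w_\lambda\in W_M$ such that
\begin{equation}\label{FixEq}
w\sigma(v)=v+\lambda-\nu
\end{equation}
has an $M$-dominant solution $v\in V$.
\item[\textup{(2)}] All solutions of \eqref{FixEq} lie in one $M$-alcove $\afr_\lambda$. It is the only $M$-alcove stable under $x_\lambda\sigma$, where $x_\lambda=\eps^\lambda w_\lambda$.
\item[\textup{(3)}] One has $\tfrac12\ell(w_\lambda)=\pair{\rho}{\nu-\lambda}=\pair{\rho}{w_\lambda^{-1}\lambda-\nu}$.
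\end{enumerate}
Moreover, the $x_\lambda$ are exactly those $\Wt_M$-$\sigma$-conjugates $x\in W\eps^\mu W$ of $\tau$ for which $x\sigma$ stabilizes an $M$-dominant $M$-alcove.
\end{proposition}

For superbasic $b$, part (1) amounts to the inversion of the sweep map, which is used in \cite{HV}. The idea of applying Brouwer's theorem to a Weyl chamber appears in \cite{MTW}.

\begin{proof}
\emph{Existence.} Let $v^+$ be the $M$-dominant element of $W_Mv$, and put $\delta:=\nu-\lambda^\diamond$. The equation $\sigma v_1=v_1+\lambda-\lambda^\diamond$ has a solution $v_1$. Adding a large $\sigma$-invariant regular dominant vector, we may assume that $v_1$ is dominant. Let $D$ be the closed convex set of $M$-dominant points of $v_1+V_M$. The continuous map
\[
f(v):=\sigma^{-1}\bigl((v+\lambda-\nu)^+\bigr)
\]
preserves $D$. Replacing a point by its dominant conjugate does not increase its distance to a dominant point. Therefore
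\[
|f(v)-v_1|\le|v+\lambda-\nu-\sigma v_1|=|v-v_1-\delta|.
\]
As $\delta$ has positive coefficients at all simple coroots of $M$, the scalar product $(v,\delta)$ tends to infinity when $v$ tends to infinity in $D$. So the right hand side is at most $|v-v_1|$ outside a bounded subset of $D$. Hence $f$ preserves the intersection of $D$ with a large closed ball around $v_1$. By Brouwer's theorem it has a fixed point, and this solves \eqref{FixEq} for some $w\in W_M$.

\emph{Proof of (2).} Let $w\in W_M$ be such that \eqref{FixEq} has a solution, and put $x:=\eps^\lambda w$. By Lemma~\ref{LeviType} we have $\kappa_M(x)=\kappa_M(\tau)$. So the element $\tau'\in\Wt_M$ of length zero with the same image in $\pi_1(M)$ as $x$ is $\sigma$-conjugate to $\tau$ by an element of length zero. The transformation $x\sigma$ acts on the types of facets of $V/V^M$ through $\tau'\sigma$. By the transitivity recalled in Section~\ref{Superbasic}, every facet stable under $x\sigma$ is an alcove. The fixed points of $x\sigma$ in $V/V^M$ thus form an affine subspace that meets no wall, so there is exactly one. This proves (2). If $\xi\in\Wt_M$ maps the stable alcove to the base alcove, then $\xi x\sigma(\xi)^{-1}$ has length zero. Hence $x$ is $\Wt_M$-$\sigma$-conjugate to $\tau$.

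\emph{Uniqueness.} Let $(w,v)$ and $(w',v')$ be two solutions with $v$ and $v'$ dominant for $M$. They are then strictly dominant by (2). We have
\[
|w\sigma v-w'\sigma v'|=|v-v'|=|\sigma v-\sigma v'|,
\]
and so $(w\sigma v,w'\sigma v')=(\sigma v,\sigma v')$. For strictly dominant vectors this forces $w=w'$.

\emph{Proof of (3).} For $u\in V$ put $n(u):=\sum_\alpha\lfloor|\pair{\alpha}{u}|\rfloor$, summed over the positive roots of $M$. This function is invariant under $W_M$, under $\sigma$ and under translation by $V^M$. Let $u$ lie in a dominant $M$-alcove, and let $\chi$ be a cocharacter with $|\pair{\alpha}{\chi}|\le1$ for all roots. Comparing term by term gives
\[
n(u+\chi)=n(u)+2\pair{\rho_M}{\chi}+\#\set{\alpha>0\text{ in }M}{\pair{\alpha}{u+\chi}<0}.
\]
Put $\lambda':=w^{-1}\lambda$. We apply the formula to $v+\lambda=w\sigma v+\nu$ and to $\sigma v-\lambda'=w^{-1}v-\nu$. In both cases $n(u+\chi)=n(u)$, and the last term is $\ell(w)$. Thus
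\[
\ell(w)=-2\pair{\rho_M}{\lambda}=2\pair{\rho_M}{\lambda'}.
\]
Now (3) follows, because $\rho$ and $\rho_M$ are $\sigma$-invariant and agree on $V_M$, which contains $\nu-\lambda^\diamond$ and $\lambda'-\lambda$, and because $\pair{\rho_M}{\nu}=0$.

\emph{The last assertion.} Let $x=\eps^\lambda w$ be a $\Wt_M$-$\sigma$-conjugate of $\tau$ with $\lambda\in W\mu$, and let $x\sigma$ stabilize the dominant $M$-alcove $\afr$. Then $\nu-\lambda^\diamond\in V_M$ by Lemma~\ref{LeviType}. The barycenter of $\afr\cap V_M$ solves the $V_M$-component of \eqref{FixEq}. The $V^M$-component of $\lambda-\nu$ has average zero, so it lies in $(\sigma-1)V^M$. Hence \eqref{FixEq} has a solution $v\in\afr$. Averaging gives $\nu-\lambda^\diamond=(\sigma v-w\sigma v)^\diamond$, which is a non-negative combination of the simple coroots of $M$. Thus $\lambda\in\Lambda(b)$ and $x=x_\lambda$.
\end{proof}

\section{Zip strata in Newton strata}

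\subsection{Decomposition of $X_\mu(b)$}

For an $M$-alcove $\afr$ let $I_\afr\subseteq M(L)$ be its Iwahori subgroup, and put $H_\afr:=I_\afr N(L)$. The Iwasawa decomposition of $G$ and the Iwahori--Bruhat decomposition of $M$ give
\begin{equation}\label{Iwasawa}
G(L)=\coprod_{\chi\in X_*(T)}H_\afr\,\eps^\chi K.
\end{equation}
The $H_\afr$-orbits are locally closed sub-ind-schemes of the affine Grassmannian, and a bounded subset meets only finitely many of them. If $\afr$ is $M$-dominant, then $H_\afr\cap K=(I_\afr\cap K)N(\Ocal)$ is connected and has image $B(\Bbbk)$ in $G(\Bbbk)$. In this case the cell decomposition of $\Fl_\mu$ and \eqref{Iwasawa} show that
\begin{equation}\label{MinusculeCell}
H_\afr\eps^\chi K\cap K\eps^\mu K=\begin{cases}
(H_\afr\cap K)\eps^\chi K,&\text{if }\chi\in W\mu;\\
\emptyset,&\text{otherwise}.
\end{cases}
\end{equation}
For $\lambda\in\Lambda(b)$ fix a representative $\dot x_\lambda$ and define
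\[
X^\lambda:=X_\mu(\dot x_\lambda)\cap H_{\afr_\lambda}K/K.
\]
If $g^{-1}b\sigma(g)=\dot x_\lambda$, then multiplication by $g$ embeds $X^\lambda$ into $X_\mu(b)$, compatibly with the zip strata. We call the image a \emph{piece of type $\lambda$}. Such $g$ exist, and they form one coset of $J_b$. So $J_b$ permutes the pieces of type $\lambda$ transitively.

\begin{lemma}\label{Cover}
Let $\afr_0$ be the base alcove of $M$. Every non-empty intersection of $X_\mu(b)$ with an $H_{\afr_0}$-orbit is a piece of type $\lambda$ for some $\lambda\in\Lambda(b)$.
\end{lemma}

\begin{proof}
Write the orbit as $H_{\afr_0}\dot\xi K/K$ with $\xi\in\Wt_M$. Multiplying $\xi$ on the right by an element of $W_M$, we may assume that $\afr:=\xi^{-1}\afr_0$ is dominant. Put $\dot x:=\dot\xi^{-1}b\sigma(\dot\xi)$. Then $x\sigma$ stabilizes $\afr$, so $\dot x\sigma(H_\afr)\dot x^{-1}=H_\afr$. Multiplication by $\dot\xi^{-1}$ maps the given intersection onto $X_\mu(\dot x)\cap H_\afr K/K$.

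For $h\in H_\afr$ we have $h^{-1}\dot x\sigma(h)\in H_\afr\dot x$. As the intersection is non-empty, \eqref{MinusculeCell} gives $x\in W\eps^\mu W$. Hence $x=x_\lambda$ and $\afr=\afr_\lambda$ for some $\lambda$, by Proposition~\ref{FixedPoint}. By Lang's theorem for $T(\Ocal)$ we can choose $\dot\xi$ such that $\dot x=\dot x_\lambda$.
\end{proof}

\subsection{The structure of one piece}

Fix $\lambda\in\Lambda(b)$. Write $x:=x_\lambda$, $H:=H_{\afr_\lambda}$ and $H_0:=H\cap K$. By Proposition~\ref{FixedPoint}(3) we may put
\begin{equation}\label{DefD}
d(\lambda):=\pair{\rho}{\mu-w_\lambda^{-1}\lambda}=\pair{\rho}{\mu-\nu}-\tfrac12\ell(w_\lambda)=\pair{\rho}{\mu-\nu}-\sum_Oc_O(\lambda).
\end{equation}

\begin{proposition}\label{Piece}
The scheme $X^\lambda$ is an increasing union of closed subvarieties $X^{\lambda,j}$ such that every bounded subset lies in one of them, and such that the following holds for each $j$.
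\begin{enumerate}
\item[\textup{(1)}] $X^{\lambda,j}$ is non-empty of pure dimension $d(\lambda)$. Its irreducible components are conjugate under $J_{\dot x}$.
\item[\textup{(2)}] The locus in $X^{\lambda,j}$ defined by $Z$ has dimension $d(\lambda)-c(x,Z)$. It is dense if $c(x,Z)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\theta$ be the automorphism $h\mapsto\dot x\sigma(h)\dot x^{-1}$ of $H$, and put $\Lcal(h):=h^{-1}\theta(h)$. Then
\[
X^\lambda=\Lcal^{-1}(Y)/H_0,\qquad\text{where } Y:=\set{h\in H}{h\dot x\in K\eps^\mu K}.
\]
Let $h\in Y$. By \eqref{MinusculeCell} we can write $h\dot x=h_0\dot xk$ with $h_0\in H_0$ and $k\in K$. Then $k$ lies in $\dot x^{-1}H\dot x\cap K=\sigma(H_0)$. Therefore
\begin{equation}\label{YProduct}
Y=H_0\,\theta(H_0).
\end{equation}
Put $Y_Z:=\set{h\in Y}{h\dot x\in Z}$.

\emph{Passage to finite dimension.} Let $v\in\afr_\lambda$ solve \eqref{FixEq}. Choose a $\sigma$-invariant $\zeta\in V^M$ that is positive on the roots of $N$. For a real number $j$ put $v_j:=v+j\zeta$. We only use those $j$ for which all roots of $N$ take positive, non-integral values on $v_j$. For $t\ge0$ let $H^j_t$ be the intersection of $P(L)$ with the Moy--Prasad subgroup of depth $t$ at $v_j$. It is generated by the elements of depth at least $t$ in $T(\Ocal)$ and by the $U_\alpha(\eps^n\Ocal)$, where $\alpha$ is a root of $P$ and $n+\pair{\alpha}{v_j}\ge t$.

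The groups $H^j:=H^j_0$ contain $H_0$ and exhaust $H$. We put $X^{\lambda,j}:=X^\lambda\cap H^jK/K$. By \eqref{FixEq} we have $x\sigma(v_j)=v_j-\nu$, and $\nu$ is non-negative on all roots of $P$. Hence $\theta(H^j_t)\subseteq H^j_t$ for all $t$.

Fix $t$ so large that $H^j_t\subseteq K_1$. Then $\bar H:=H^j/H^j_t$ is a connected solvable algebraic group, and $\theta$ induces an endomorphism of it. A bar will denote images in $\bar H$. The sets $Y$ and $Y_Z$ lie in $H^j$ and are stable under left multiplication by $H^j_t$. So $X^{\lambda,j}=\bar\Lcal^{-1}(\bar Y)/\bar H_0$, and the locus defined by $Z$ is $\bar\Lcal^{-1}(\bar Y_Z)/\bar H_0$.

\emph{The Lang map.} The successive quotients of the filtration of $H^j$ are $T(\Bbbk)$, on which $\theta$ acts by $w_\lambda\sigma$, and finite-dimensional $\Bbbk$-vector spaces, on which $\theta$ acts $\sigma$-linearly. On each of them $\theta-1$ has finite kernel and is therefore surjective. By d\'evissage, $\Gamma:=\bar H^\theta$ is finite and $\bar\Lcal$ is surjective. As $\bar\Lcal$ is an orbit map, it induces a homeomorphism $\Gamma\backslash\bar H\to\bar H$. By completeness $\Lcal$ is also surjective on $H^j_t$. So every element of $\Gamma$ lifts to $(H^j)^\theta\subseteq J_{\dot x}$.

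\emph{Dimensions.} By \eqref{YProduct}, $\bar Y$ is an orbit of the connected group $\bar H_0\times\bar H_0$. So it is locally closed and irreducible. Hence $\bar\Lcal^{-1}(\bar Y)$ has pure dimension $\dim\bar Y$, and $\Gamma$ permutes its components transitively. The map $h\mapsto(h\dot x)^{-1}K$ induces a bijective morphism from $\bar H_0\backslash\bar Y$ onto
\[
\sigma(H_0)\dot x^{-1}K/K=C_{-w_\lambda^{-1}\lambda}.
\]
Thus $\dim\bar Y-\dim\bar H_0=d(\lambda)$ by \eqref{CellDim}. This proves (1).

For $h_1,h_2\in H_0$ the element $h_1\theta(h_2)\dot x=h_1\dot x\sigma(h_2)$ is $K$-$\sigma$-conjugate to $h_2h_1\dot x$. So $\bar Y_Z$ and $B_Z(x)$ have the same inverse image under the two maps
\[
\bar Y\longleftarrow\bar H_0\times\bar H_0\longrightarrow B,
\]
which send $(h_1,h_2)$ to $h_1\theta(h_2)$ and to the reduction of $h_2h_1$. Both maps are open surjections with equidimensional fibers. By \eqref{CodimB}, $\bar Y_Z$ has codimension $c(x,Z)$ in $\bar Y$. Taking inverse images under the open map $\bar\Lcal$, which has finite fibers, gives (2).
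\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{ThmDim}]
By Lemma~\ref{Cover} every bounded subset of $X_\mu(b)$ is covered by finitely many pieces, and pieces of every type $\lambda\in\Lambda(b)$ exist. By Proposition~\ref{Piece}(2), $\dim X_\mu(b)_Z$ is therefore the maximum of the numbers $d(\lambda)-c(x_\lambda,Z)$. Now use \eqref{DefD}.
\end{proof}

For Theorem~\ref{ThmGeneric} we use two known results.
\begin{enumerate}
\item[(a)] $X_\mu(b)$ is equidimensional. See \cite{HV}, Section~3, and \cite{Tak} for the general case in mixed characteristic.
\item[(b)] Let $\lambda_b\in X_*(T)_\sigma$ be the unique element with the same Kottwitz invariant as $b$ such that $0\le c_O(\lambda_b)<1$ for all $O$. The number of $J_b$-orbits of top-dimensional components of $X_\mu(b)$ is the sum of the multiplicities in $V_\mu$ of the weights with image $\lambda_b$ (\cite{ZZ}, \cite{Nie}). For minuscule $\mu$ this number is $\#\Ltop(b)$.
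\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{ThmGeneric}]
By (b) the set $\Ltop(b)$ is non-empty. The classes of the $c_O(\lambda)$ modulo $\ZZ$ do not depend on $\lambda\in W\mu$. So \eqref{DefD} shows that $d(\lambda)$ attains its maximum on $\Lambda(b)$ exactly on $\Ltop(b)$. This maximum is $\dim X_\mu(b)$.

Let $\lambda\in\Ltop(b)$. The closure of an irreducible component of a piece of type $\lambda$ has dimension $\dim X_\mu(b)$, so it is an irreducible component of $X_\mu(b)$. By Proposition~\ref{Piece}(1) the components obtained in this way form one $J_b$-orbit. This defines a map from $\Ltop(b)$ to the set of orbits.

An irreducible component of $X_\mu(b)$ is bounded, so one piece contains a dense subset of it. By (a) the type of this piece lies in $\Ltop(b)$. Hence the map is surjective, and by (b) it is bijective.

By Proposition~\ref{Piece}(2), the generic zip stratum of a component attached to $\lambda$ is the generic zip stratum of $Ix_\lambda I$. Assertions (1) and (2) now follow from Propositions~\ref{Rotation} and~\ref{GenericBruhat}.
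\end{proof}

\subsection{Shimura varieties}

Let $S$ be the geometric special fiber of the integral canonical model of a Shimura variety of Hodge type, with hyperspecial level at a prime $p>2$. Let $F=\mathbb{Q}_p$, and normalize $\mu$ such that the Frobenius of the Dieudonn\'e module at a point of $S$ is given by an element of $K\eps^\mu K$. Let $S^b$ be the Newton stratum of $b$, and let $S^b_Z$ be its intersection with the Ekedahl--Oort strata in $Z$.

\begin{corollary}\label{Shimura}
One has $\dim S^b_Z=\pair{2\rho}{\nu}+\dim X_\mu(b)_Z$. The Ekedahl--Oort strata that contain a generic point of $S^b$ are exactly those indexed by $\gamma(x_\lambda)$ for $\lambda\in\Ltop(b)$. The corresponding Bruhat strata are given by Theorem~\ref{ThmGeneric}(2).
\end{corollary}

\begin{proof}
We use the almost product structure of Oort and Mantovan, proved for Hodge type in \cite{Ham}. Up to perfection, $S^b$ is covered by finitely many finite morphisms $\mathrm{Ig}\times C\to S^b$. Here $\mathrm{Ig}$ is an Igusa variety of finite level, of pure dimension $\pair{2\rho}{\nu}$, and $C$ runs through representatives of the $J_b$-orbits of components of $X_\mu(b)$. The Dieudonn\'e module with its tensors at the image of $(i,gK)$ is given by $g^{-1}b\sigma(g)$. So the inverse image of $S^b_Z$ is $\mathrm{Ig}\times(C\cap X_\mu(b)_Z)$. All the products $\mathrm{Ig}\times C$ have the same pure dimension, and the assertions follow.
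\end{proof}

\section{The example of unitary groups}

\subsection{Ranks of triangular matrices}

Let $\lambda_1,\lambda_2\in\{0,1\}^n$, and let $\beta\in\GL_n(\Ocal)$ be upper triangular. The rank of $\eps^{\lambda_1}\beta\eps^{\lambda_2}$ modulo $\eps$ is the rank of a submatrix of $\beta$ modulo $\eps$. Its rows are the positions of the zeros of $\lambda_1$, and its columns are the positions of the zeros of $\lambda_2$. By K\H{o}nig's theorem on matchings, for generic $\beta$ this rank is
\begin{equation}\label{Koenig}
\min_{0\le m\le n}\bigl(\#\set{i\le m}{\lambda_{1,i}=0}+\#\set{j>m}{\lambda_{2,j}=0}\bigr).
\end{equation}
The $a$-number of a Dieudonn\'e module with Frobenius $\varphi$ is $\rk\varphi-\rk\varphi^2$, where ranks are taken modulo $p$.

\begin{example}
Let $G=\GL_n$, and write $\lambda^{\le m}$ for the sum of the first $m$ entries of $\lambda$. The set $\Ltop(b)$ consists of the element with $\lambda^{\le m}=\lfloor\nu^{\le m}\rfloor$. Put $\lambda':=w_\lambda^{-1}\lambda$. By \eqref{FixEq} we have $\lambda'-\nu=v-w_\lambda^{-1}v$, and hence $\lambda'^{\le m}\ge\lceil\nu^{\le m}\rceil$.

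On a block $\GL_h$ of $M$ the non-zero fractional parts of the $\nu^{\le m}$ are $1/h,\dots,(h-1)/h$. So Proposition~\ref{FixedPoint}(3) gives
\[
\sum_m(\lambda'^{\le m}-\lambda^{\le m})=\ell(w_\lambda)=\#\Delta_b.
\]
It follows that $\lambda'^{\le m}=\lceil\nu^{\le m}\rceil$ for all $m$. By \eqref{Koenig} the generic $a$-number is $\max_m(\lambda'^{\le m}-\lambda^{\le m})\le1$. This recovers Oort's theorem for $p$-divisible groups.
\end{example}

\subsection{The supersingular locus for $\GU(r,s)$}

Let $G$ be the unramified group of unitary similitudes in $n=r+s$ variables over $\mathbb{Q}_p$. Over $L$ it is $\GL_n\times\mathbb{G}_m$, and $\mu=((1^r,0^s),1)$. We omit the last coordinate. Then $W\mu$ is the set of words with $r$ ones and $s$ zeros, and $(\sigma\lambda)_j=1-\lambda_{n+1-j}$.

The Bruhat strata are given by $\eta=(2^k,1^{n-2k},0^k)$ for $0\le k\le r$. The Dieudonn\'e module is the sum of two dual summands of rank $n$. On the stratum with index $k$, the map $\varphi^2$ has rank $k$ modulo $p$ on each summand. So the $a$-number is $n-2k$.

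\begin{proof}[Proof of Theorem~\ref{ThmUnitary}]
Let $b$ be basic, so that $\nu$ is central. By Corollary~\ref{Shimura} we may work with $X_\mu(b)$.

\emph{The pieces.} For $i<n/2$, the orbit $O$ of the $i$-th simple root has
\[
c_O(\lambda)=\sum_{j\le i}(\lambda_{n+1-j}-\lambda_j).
\]
For $i=n/2$, the value $c_O(\lambda)$ is half of this sum, and it is congruent to $r/2$ modulo $\ZZ$.

If $rs$ is even, then $\Delta_b=\emptyset$, and $\Lambda(b)$ is the set of palindromic words. If $rs$ is odd, then $\Delta_b$ consists of the middle root. The set $\Lambda(b)$ then consists of the words $\mathsf{a}\,01\,\bar{\mathsf{a}}$, and $w_\lambda$ is the middle reflection by Proposition~\ref{FixedPoint}(3). In both cases $\Lambda(b)=\Ltop(b)$, the word $\lambda':=w_\lambda^{-1}\lambda$ runs through the symmetric words, and $\sigma\lambda=1-\lambda'$.

So the invariant $k$ of $\beta\dot x_\lambda$ is the rank of the submatrix of $\sigma(\beta)$ with rows at the zeros and columns at the ones of $\lambda'$. This is an arbitrary matrix supported on the Ferrers diagram
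\[
\Phi:=\set{(i,j)}{i<j,\ \lambda'_i=0,\ \lambda'_j=1},
\]
which has $d(\lambda)=\lfloor rs/2\rfloor$ boxes. By Proposition~\ref{Piece}, the locus $a=n-2k$ in $X^\lambda$ has the same dimension as the variety $R_k(\Phi)$ of matrices of rank $k$ supported on $\Phi$. By \eqref{Koenig} the generic rank is $r-h$, where $h$ is the height of $\lambda'$. This proves (1).

\emph{The case $k\ge r/2$.} Put $r':=\lfloor r/2\rfloor$ and $s':=\lfloor s/2\rfloor$. View $\lambda'$ as a path from level $0$ to level $r-s$ that goes up at each one and down at each zero. If the level after $i$ steps is $S_i$, then
\begin{equation}\label{Mirror}
S_{n-i}=r-s-S_i\qquad\text{for } 0\le i\le r'+s'.
\end{equation}
If $r=s$, then $S_1=1$ or $S_{n-1}=1$. Hence $h\ge1$ for every word, and the rank $k=r$ does not occur. Now let $0\le h\le r'$, with $h\ge1$ if $r=s$. By \eqref{Mirror}, the symmetric word with
\[
\mathsf{a}=1^h\,0^h\,(01)^{r'-h}\,0^{s'-r'}
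\]
has height $h$. So each of the remaining values $k=r-h\ge r/2$ is generic on some component.

\emph{The case $k\le r'$.} Let $f_1\le\dots\le f_r$ be the lengths of the columns of $\Phi$, and put $\delta_t:=f_t-t+1$. The $t$-th up-step of the path starts at level $-\delta_t$.

We partition $R_k(\Phi)$ according to the set $A=\{t_1<\dots<t_k\}$ of columns that do not lie in the span of the preceding ones. The part indexed by $A$ is non-empty if and only if $f_{t_i}\ge i$ for all $i$. A column $t\in A$ contributes $f_t$ to its dimension, and any other column contributes the number of elements of $A$ before it. So its dimension is
\begin{equation}\label{RankDim}
\sum_{i=1}^k\bigl(f_{t_i}+r-t_i-(k-i)\bigr)=\sum_{t\in A}\delta_t+k(r-1)-\binom k2.
\end{equation}

Call an up-step \emph{low} if $\delta_t\ge s-r+1$. The up-step in the middle word $\mathsf m$, if there is one, is not low. By \eqref{Mirror}, the mirror image of a low up-step starts at a level $\ge0$, so it is not low. Hence at most $r'$ up-steps are low.

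Suppose that some $\delta_t$ is at least $s-r+j$, where $j\ge1$. As the path ends at level $r-s$, each of the values $s-r+1,\dots,s-r+j-1$ also occurs among the $\delta_t$. Thus at most $r'-j+1$ of the $\delta_t$ are $\ge s-r+j$. Taking $j=r'-i+2$, we find that for $i\le r'$ the $i$-th largest of the $\delta_t$ is at most $s-r+r'-i+1$. So \eqref{RankDim} is at most
\[
k(s-r+r')+k(r-1)-2\binom k2=k(s+r'-k).
\]
Equality holds for $\mathsf{a}=1^{r'}0^{s'}$ and $A=\{r-r'+1,\dots,r-r'+k\}$, where $f_t=s$ for all $t\in A$. This proves (2).
\end{proof}

For $r=s=2m$, a symmetric word has height $1$ if and only if the path of $\mathsf a$ stays between the levels $-1$ and $1$. This means that $\mathsf a$ is a concatenation of $m$ blocks $01$ or $10$, which gives the number $2^m$ stated in the introduction.

\end{document}
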